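\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\begin{document}

\title{The Johnson--Lindenstrauss lemma fails in $\ell_p$ for $1<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For fixed $1<p<2$ and $D\ge1$, we study the dimension $m$ which is needed to embed $n$-point subsets of $\ell_p$ into $\ell_p^m$ with distortion $D$.

We construct sets which require $m>(\log n)^{1+\varepsilon}$, where $\varepsilon>0$ depends only on $p$ and $D$. A bound of the same form holds if $\ell_p^m$ is replaced by an arbitrary $m$-dimensional subspace of $L_p$. The sets are products of diamond-like spaces whose branching changes from one generation to the next.

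This confirms a conjecture of Naor and Ren. Together with earlier results it shows that $p=2$ is the only exponent for which $\ell_p$ admits dimension reduction to $O(\log n)$ coordinates with bounded distortion.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider a question which goes back to Johnson and Lindenstrauss \cite[Problem 3]{JL84}; see also \cite[Question 13]{Nao18}.

\begin{problem}\label{P:JL}
For which $p\in[1,\infty]$ are there constants $C$ and $D$ such that every $n$-point subset of $\ell_p$ embeds with distortion at most $D$ into $\ell_p^m$ with $m\le C\log n$?
\end{problem}

Here a map $f$ from a metric space $(X,d)$ to a normed space has {\it distortion at most $D$}, or is a {\it $D$-embedding}, if after multiplication by a positive scalar it satisfies
\[
d(x,y)\le\|f(x)-f(y)\|\le D\,d(x,y)\qquad(x,y\in X).
\]
The map need not be linear. All logarithms are to base $2$. The following is known about Problem~\ref{P:JL}.

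\begin{itemize}
\item[{\bf (A)}] For $p=2$ the answer is positive; this is the Johnson--Lindenstrauss lemma \cite{JL84}. For every $p$, equilateral sets show that dimension of order $\log n$ is necessary.

\item[{\bf (B)}] For $p=1$ and $p=\infty$ the dimension has to be a power of $n$. The first result is due to Brinkman and Charikar \cite{BC05}, with other proofs in \cite{LN04,Reg13}. For the second see Matou\v sek \cite{Mat96}.

\item[{\bf (C)}] For $2<p<\infty$, Naor and Ren \cite{NR26} recently showed that nets in Euclidean spheres require dimension of order at least $(\log n/(\log\log n)^2)^{p/2}$.

\item[{\bf (D)}] For $1<p<2$, logarithmic dimension cannot be reached by linear maps \cite{LMN05} or by isometries \cite{Bal90}. In the other direction, dimension $n^{o(1)}$ suffices for every fixed $D>1$ \cite{OAI26}. For general maps with a large fixed distortion we know of no earlier lower bound of higher order than $\log n$.
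\end{itemize}

Naor and Ren \cite[Section 1.1]{NR26} single out the remaining range and conjecture that the answer there is negative.

\begin{problem}[Naor and Ren]\label{P:NR}
Show that the property in Problem~\ref{P:JL} fails for every $p\in(1,2)$.
\end{problem}

Our goal is to solve Problem~\ref{P:NR}, in the following quantitative form.

\begin{theorem}\label{T:Main}
For every $p\in(1,2)$ there is $c=c(p)\in(0,1)$ with the following property. For all integers $n\ge16$ and $m\ge\log n\cdot\log\log n$ there is an $n$-point subset of $\ell_p$, every embedding of which into $\ell_p^m$ has distortion at least
\[
c\left(\frac{\log\log n}{\log(m/\log n)}\right)^{\frac1p-\frac12}.
\]
\end{theorem}

\begin{corollary}\label{C:Dim}
Let $1<p<2$, $D\ge1$ and $\varepsilon=\varepsilon(p,D)=\left(\frac{c}{2D}\right)^{2p/(2-p)}$. For all sufficiently large $n$ there is an $n$-point subset of $\ell_p$ which has no $D$-embedding into $\ell_p^m$ with $m\le(\log n)^{1+\varepsilon}$.
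\end{corollary}

In view of {\bf (A)}--{\bf (C)}, the answer to Problem~\ref{P:JL} is therefore: {\it only for $p=2$}.

The starting point of the proof is an idea of Ostrovskii and Randrianantoanina \cite{OR16}. They embed weighted diamond graphs into spaces of low dimension one generation at a time. A new vertex goes to the midpoint of its two parents, shifted by a vector from a separated set in a block of coordinates reserved for its generation. A block of dimension about $\log q$ has room for $q$ such shifts. We build our sets by the same recipe, and we use the count in the opposite direction: $q$ separated shifts cannot be stored in far fewer than $\log q$ coordinates.

Informally, the argument is as follows. Put $j$ diamonds with $q$ branches each side by side in an $\ell_p$-sum, and suppose that the target has about $j\log q$ coordinates. The shifts of one diamond cannot occupy far fewer than $\log q$ coordinates. They cannot occupy far more either, since the shifts of the $j$ diamonds must add up as in $\ell_p$. So the coordinates of a unit shift have size about $(\log q)^{-1/p}$. We use $t$ generations with the same value of $j\log q$ and very different values of $q$. A shortest segment in our set carries one shift from each generation. In the set these shifts are orthogonal, and their sum has norm $\sqrt t$. In the target they have coordinates of $t$ different sizes, and this costs $t^{1/p}$.

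Several other ingredients have well-known sources. Comparing edges and diagonals of cubes in $L_p$ is due to Enflo \cite{Enf69}. Following a convex functional of the increments through the generations of a diamond graph is the method of \cite{LN04,Reg13}. Lacunary sums like our curves appear in Assouad's theorem \cite{Ass83}. The principle that functions of very different heights behave in $L_p$ like disjointly supported ones goes back to Kadec and Pe\l czy\'nski \cite{KP62}.

In Section~\ref{S:Hamming} we determine the size of the coordinates in a low-dimensional embedding of a Hamming space (Proposition~\ref{P:Window}). In Section~\ref{S:Example} we construct the sets and prove Theorem~\ref{T:Main}. In Section~\ref{S:General} we pass to arbitrary subspaces of $L_p$ and state what remains open.

Throughout the paper $1<p<2$ is fixed, and
\[
p'=\frac p{p-1},\qquad \kappa=\frac1p-\frac12,\qquad [q]=\{1,\dots,q\}.
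\]

\section{Low-dimensional embeddings of Hamming spaces}\label{S:Hamming}

\subsection{Convex functions which detect coordinates of a given size}

\begin{definition}
For $0<a\le b$, $y\ge0$ and $v=(v_\nu)_{\nu=1}^m\in\R^m$ let
\[
\Phi_{a,b}(y)=\int_{a/2}^{b}\max\{y-z,0\}\,z^{p-2}\,dz,
\qquad
\Phi_{a,b}[v]=\sum_{\nu=1}^m\Phi_{a,b}(|v_\nu|).
\]
\end{definition}

\begin{lemma}\label{L:Phi}
{\bf (i)} The function $v\mapsto\Phi_{a,b}[v]$ is nonnegative, convex, and nondecreasing in each $|v_\nu|$.

{\bf (ii)} $\displaystyle\sum_{\nu:\,a<|v_\nu|\le b}|v_\nu|^p\le 8\,\Phi_{a,b}[v]$.

{\bf (iii)} If the intervals $(a_i/2,b_i)$ are pairwise disjoint, then
\[
\sum_i\Phi_{a_i,b_i}[v]\le\frac{\|v\|_p^p}{p(p-1)}.
\]
\end{lemma}

\begin{proof}
The integrand is a nonnegative, convex and nondecreasing function of $y$, which gives {\bf (i)}. If $a<y\le b$, then, since $p<2$,
\[
\Phi_{a,b}(y)\ge y^{p-2}\int_{y/2}^y(y-z)\,dz=\frac{y^p}8.
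\]
This gives {\bf (ii)}. Statement {\bf (iii)} follows from $\int_0^y(y-z)z^{p-2}dz=\frac{y^p}{p(p-1)}$.
\end{proof}

\subsection{Two counting estimates}

The first estimate is a crude form of a standard bound for entropy numbers; see \cite{Sch84} for the sharp one.

\begin{lemma}\label{L:Cover}
Let $A>0$ and $N\in\N$. The set $\{v\in\R^m:\|v\|_1\le A\}$ can be covered by $(2m+1)^N$ closed $\ell_p$-balls of radius $AN^{-1/p'}$.
\end{lemma}

\begin{proof}
Round each coordinate of $v$ towards zero to a multiple of $A/N$. The result is $A/N$ times an integer vector of $\ell_1$-norm at most $N$. Such an integer vector is a sum of $N$ terms, each of which is $0$ or plus or minus a unit coordinate vector, so there are at most $(2m+1)^N$ of them. The rounding error $w$ satisfies $\|w\|_p^p\le\|w\|_\infty^{p-1}\|w\|_1\le A^pN^{1-p}$.
\end{proof}

\begin{lemma}\label{L:Hamming}
Let $q\ge2^8$ and $Q\subseteq[q]^j$. If any two elements of $Q$ differ in fewer than $3j/4$ places, then $|Q|\le q^{-j/8}q^j$.
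\end{lemma}

\begin{proof}
Every element of $Q$ agrees with a fixed element of $Q$ in more than $j/4$ places. There are at most $2^j$ choices for this set of places. Hence $|Q|\le2^jq^{3j/4}\le q^{7j/8}$.
\end{proof}

\subsection{The size of the coordinates}

We use the inequality of von Bahr and Esseen \cite{BE65}: if $\xi_1,\dots,\xi_j$ are real martingale differences, then
\begin{equation}\label{E:BE}
\E\Big|\sum_{u=1}^j\xi_u\Big|^p\le2\sum_{u=1}^j\E|\xi_u|^p .
\end{equation}

Let $\beta=(\beta_1,\dots,\beta_j)$ be uniformly distributed in $[q]^j$, and let $\beta^u$ be obtained from $\beta$ by replacing $\beta_u$ with an independent copy.

\begin{proposition}\label{P:Window}
Let $j,q,m\in\N$, $D\ge1$ and $0<a\le b$ satisfy
\begin{align}
\log q&\ge32\log(2m+1),\label{E:q}\\
b^p&\ge32\,(400D^p)^{p'}\,\frac{\log(2m+1)}{\log q},\label{E:b}\\
a^p&\le(800D^{p/2})^{-1/\kappa}\,\frac jm.\label{E:a}
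\end{align}
Suppose that a map $F:[q]^j\to\ell_p^m$ has the following properties.
\begin{itemize}
\item[{\bf (F1)}] $\|F(x)-F(y)\|_p\le D$ if $x$ and $y$ differ in one place.
\item[{\bf (F2)}] $\|F(x)-F(y)\|_p\ge j^{1/p}/40$ if $x$ and $y$ differ in at least $3j/4$ places.
\end{itemize}
Then
\[
\frac1j\sum_{u=1}^j\E\,\Phi_{a,b}\big[F(\beta)-F(\beta^u)\big]\ge2^{-26}.
\]
\end{proposition}

\begin{proof}
Let $\E_u$ denote the conditional expectation given $\beta_1,\dots,\beta_u$, and put
\[
d_u=\E_uF(\beta)-\E_{u-1}F(\beta)=\E_u\big(F(\beta)-F(\beta^u)\big).
\]
By {\bf (F1)}, $\|d_u\|_p\le D$ at every point. By Jensen's inequality and Lemma~\ref{L:Phi}{\bf (i)},
\begin{equation}\label{E:Jensen}
\E\,\Phi_{a,b}[d_u]\le\E\,\Phi_{a,b}\big[F(\beta)-F(\beta^u)\big].
\end{equation}
Write $d_u=d_u^++d_u^-+d_u^0$, where the three vectors retain the coordinates of $d_u$ whose absolute values lie in $(b,\infty)$, in $[0,a]$ and in $(a,b]$, respectively. For $*\in\{+,-,0\}$ let
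\[
M^*=\sum_{u=1}^j\big(d_u^*-\E_{u-1}d_u^*\big).
\]
Each $M^*$ is a sum of martingale differences. Since $\E_{u-1}d_u=0$, we have
\[
F(\beta)-\E F(\beta)=M^++M^-+M^0.
\]
Put $\rho=j^{1/p}/200$.
\medskip

{\it Small coordinates.} We have $\|d_u^-\|_2^2\le a^{2-p}D^p$. By orthogonality of martingale differences, $\E\|M^-\|_2^2\le ja^{2-p}D^p$. Since $\|v\|_p\le m^\kappa\|v\|_2$ on $\R^m$, condition \eqref{E:a} gives
\begin{equation}\label{E:Small}
\E\|M^-\|_p\le m^\kappa j^{1/2}a^{1-p/2}D^{p/2}
=j^{1/p}\Big(\frac{ma^p}j\Big)^{\kappa}D^{p/2}\le\frac\rho4.
\end{equation}

{\it Large coordinates.} We have $\|d_u^+\|_1\le b^{1-p}D^p$ at every point, and hence
\[
\|M^+\|_1\le A:=2jb^{1-p}D^p.
\]
Let $N=\lceil(A/\rho)^{p'}\rceil$. Note that $(A/\rho)^{p'}=(400D^p)^{p'}jb^{-p}$. By \eqref{E:b} and \eqref{E:q},
\[
N\log(2m+1)\le\log(2m+1)+\frac{j\log q}{32}\le\frac{j\log q}{16}.
\]
By Lemma~\ref{L:Cover}, all values of $M^+$ lie in a union of at most $q^{j/16}$ balls of radius $\rho$ in $\ell_p^m$.
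\medskip

{\it The remaining coordinates.} We claim that $\E\|M^0\|_p>\rho/4$. Otherwise, by \eqref{E:Small} and Markov's inequality, $\|M^-+M^0\|_p\le\rho$ with probability at least $\frac12$. On this event $F(\beta)$ lies in a fixed union of at most $q^{j/16}$ balls of radius $2\rho$. Each of these balls has diameter $4\rho<j^{1/p}/40$. By {\bf (F2)} and Lemma~\ref{L:Hamming}, it contains $F(\beta)$ with probability at most $q^{-j/8}$. Thus $\frac12\le q^{-j/16}$, which is impossible because $q\ge2^{32}$ by \eqref{E:q}. The claim follows.

Now we apply \eqref{E:BE} to each coordinate of $M^0$, and then use Lemma~\ref{L:Phi}{\bf (ii)}:
\[
\frac j{800^2}\le\Big(\frac\rho4\Big)^p\le\E\|M^0\|_p^p
\le2\cdot2^p\sum_{u=1}^j\E\|d_u^0\|_p^p
\le64\sum_{u=1}^j\E\,\Phi_{a,b}[d_u].
\]
Since $64\cdot800^2<2^{26}$, the conclusion follows from \eqref{E:Jensen}.
\end{proof}

\section{The example: products of branching diamonds}\label{S:Example}

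\begin{definition}\label{D:X}
Let $t\ge1$ and $R\ge5$ be integers, and let $J=R^t$. For $i\in[t]$ put
\[
j_i=R^{t+1-i},\qquad q_i=2^{R^i},\qquad r_i=J^{-2(i-1)}.
\]
Thus $j_1=J$, and $j_i\log q_i=R^{t+1}$ for every $i$. We use the following objects.
\begin{itemize}
\item A Euclidean space $H$ with an orthonormal basis consisting of $e_0$ and the vectors $e_{i,h}$, where $i\in[t]$ and $h\in[q_i]$.

\item The grid $G=\{0,\delta,2\delta,\dots,1\}$, where $\delta=r_t/4$, and the functions $\varphi_i(y)={\rm dist}(y,r_i\Z)$.

\item For each $i$, the partition of $[J]$ into intervals of $j_i$ consecutive integers. We denote by $B_i(s)$ the interval which contains $s\in[J]$. Observe that $B_1(s)\supseteq\dots\supseteq B_t(s)\ni s$.

\item The set $\mathcal A$ of all arrays $\alpha=(\alpha_{u,i})_{u\in[J],\,i\in[t]}$ with $\alpha_{u,i}\in[q_i]$.
\end{itemize}
For $s\in[J]$, $l\in[t]$, $\tau\in G^J$ and $\alpha\in\mathcal A$, let $x_{s,l}(\tau,\alpha)$ be the point of the $\ell_p$-sum $\ell_p^J(H)$ whose $u$-th component is
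\begin{equation}\label{E:Point}
\tau_ue_0+\sum_{\substack{1\le i\le l\\ u\in B_i(s)}}\varphi_i(\tau_u)\,e_{i,\alpha_{u,i}}.
\end{equation}
The space $X_{t,R}$ is the set of all these points, with the metric of $\ell_p^J(H)$.
\end{definition}

\begin{remark}
The curves $y\mapsto ye_0+\varphi_1(y)e_{1,h}$, $0\le y\le1$, form a diamond with $q_1$ branches. For even $R$, generation $i$ replaces each straight piece lying over an interval between consecutive points of $r_i\Z$ by $q_i$ paths of two segments. The middle vertices of these paths are the midpoint of the piece shifted by $\frac12r_ie_{i,h}$, as in the embedding of \cite{OR16}. Only $j_i$ of the $J$ components of a point take part in generation $i$. This keeps $X_{t,R}$ small although $q_i$ grows quickly.
\end{remark}

The space $H$ embeds isometrically into $L_p$ by means of Gaussian variables, and hence so does $\ell_p^J(H)$. Every finite subset of $L_p$ embeds isometrically into $\ell_p$ \cite{Bal90}. So we may regard $X_{t,R}$ as a subset of $\ell_p$.

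We shall deduce Theorem~\ref{T:Main} from the following statement.

\begin{theorem}\label{T:Example}
There are $c_0\in(0,1)$ and $C_0\ge3$, depending only on $p$, such that the following holds for all integers $t\ge1$ and $R\ge(2t)^{C_0}$. We have $\log|X_{t,R}|\le2tR^{t+1}$, and every embedding of $X_{t,R}$ into $\ell_p^m$ with $m\le R^{t+3/2}$ has distortion at least $c_0t^\kappa$.
\end{theorem}

Before proving it we record the geometric properties of $X_{t,R}$ which we need.

\subsection{Cardinality and distances}

\begin{lemma}\label{L:Size}
If $R\ge4t\log R$, then $\log|X_{t,R}|\le2tR^{t+1}$.
\end{lemma}

\begin{proof}
There are $tJ$ choices of $(s,l)$, and $|G|=4J^{2t-2}+1\le J^{2t}$. For given $s$, the point depends only on the entries $\alpha_{u,i}$ with $u\in B_i(s)$. These take $\prod_iq_i^{j_i}=2^{tR^{t+1}}$ values. Hence
\[
\log|X_{t,R}|\le\log(tJ)+2t^2J\log R+tR^{t+1}.
\]
Each of the first two terms is at most $tRJ/2=tR^{t+1}/2$.
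\end{proof}

We write $\mathbf 1_s$ for the $s$-th unit coordinate vector of $\R^J$.

\begin{lemma}\label{L:Geom}
Let $s\in[J]$, $i\in[t]$, $\tau\in G^J$ and $\alpha\in\mathcal A$.

{\bf (i)} If $\tau_s<1$, then $\|x_{s,t}(\tau+\delta\mathbf 1_s,\alpha)-x_{s,t}(\tau,\alpha)\|\le\delta\sqrt{t+1}$.

{\bf (ii)} $\|x_{s,t}(\tau,\alpha)-x_{s,i}(\tau,\alpha)\|\le r_i/J$.

{\bf (iii)} If $\tau_s\in r_i\Z$, then $x_{s,t}(\tau,\alpha)$ does not depend on $\alpha_{s,i}$.

{\bf (iv)} The point $x_{s,i}(\tau,\alpha)$ depends on $s$ only through the interval $B_i(s)$.

{\bf (v)} If $\alpha'\in\mathcal A$ differs from $\alpha$ exactly in the entries $(u,i)$ with $u\in U$, where $U\subseteq B_i(s)$, then
\[
\|x_{s,i}(\tau,\alpha)-x_{s,i}(\tau,\alpha')\|=\sqrt2\,\Big(\sum_{u\in U}\varphi_i(\tau_u)^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
In {\bf (i)} only the $s$-th component changes. It is a combination of $t+1$ orthonormal vectors whose coefficients are $1$-Lipschitz functions of $\tau_s$.

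For {\bf (ii)} we may assume that $i<t$. Generation $l$ contributes a vector of norm at most $j_l^{1/p}r_l/2$, and
\[
\sum_{l>i}j_l^{1/p}\,\frac{r_l}2\le Jr_{i+1}=\frac{r_i}J.
\]

Statement {\bf (iii)} holds because $\varphi_i(\tau_s)=0$. Statement {\bf (iv)} holds because $B_i(s)$ determines $B_1(s),\dots,B_{i-1}(s)$. Statement {\bf (v)} is read off from \eqref{E:Point}.
\end{proof}

\subsection{The shortest segments inherit the shifts of all generations}\label{S:Inherit}

Let $f:X_{t,R}\to\ell_p^m$ satisfy
\begin{equation}\label{E:f}
\|x-y\|\le\|f(x)-f(y)\|_p\le D\|x-y\|\qquad(x,y\in X_{t,R}).
\end{equation}
Choose $s\in[J]$, $\tau\in(G\setminus\{1\})^J$ and $\alpha\in\mathcal A$ uniformly and independently. The slope of $f$ on a random shortest segment is
\[
g=g(s,\tau,\alpha)=\frac{f(x_{s,t}(\tau+\delta\mathbf 1_s,\alpha))-f(x_{s,t}(\tau,\alpha))}{\delta}.
\]
By Lemma~\ref{L:Geom}{\bf (i)},
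\begin{equation}\label{E:g}
\|g\|_p\le D\sqrt{t+1}.
\end{equation}

For $i\in[t]$, let $\alpha'$ be obtained from $\alpha$ by replacing $\alpha_{s,i}$ with an independent uniform element of $[q_i]$. The effect of this change of branch is measured by
\[
\Delta_i=\frac{f(x_{s,i}(\tau,\alpha))-f(x_{s,i}(\tau,\alpha'))}{3r_i}.
\]
The next lemma controls all the vectors $\Delta_i$ by the same vector $g$.

\begin{lemma}\label{L:Inherit}
For every $i\in[t]$ and all $0<a\le b$,
\[
\E\,\Phi_{a,b}[\Delta_i]\le\E\,\Phi_{a,b}[g]+\frac{(2D/J)^p}{p(p-1)}.
\]
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{a,b}$. For $y\in G$ let $\tau^y$ denote $\tau$ with its $s$-th entry replaced by $y$. Let $y_0$ be the largest element of $r_i\Z$ not exceeding $\tau_s$, and put
\[
V(\alpha)=\frac{f(x_{s,t}(\tau,\alpha))-f(x_{s,t}(\tau^{y_0},\alpha))}{r_i}.
\]
By Lemma~\ref{L:Geom}{\bf (iii)}, $x_{s,t}(\tau^{y_0},\alpha)=x_{s,t}(\tau^{y_0},\alpha')$. Together with Lemma~\ref{L:Geom}{\bf (ii)} and \eqref{E:f}, this gives
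\begin{equation}\label{E:Three}
\Delta_i=\tfrac13\big(V(\alpha)-V(\alpha')+w\big),\qquad\|w\|_p\le2D/J.
\end{equation}

The set $I=G\cap[y_0,y_0+r_i)$ has $r_i/\delta$ elements. By telescoping,
\[
V(\alpha)=\frac1{|I|}\sum_{y\in I,\ y<\tau_s}g(s,\tau^y,\alpha).
\]
So the absolute value of each coordinate of $V(\alpha)$ is at most the average, over all $y\in I$, of the absolute value of the same coordinate of $g(s,\tau^y,\alpha)$. By Lemma~\ref{L:Phi}{\bf (i)},
\[
\Phi[V(\alpha)]\le\frac1{|I|}\sum_{y\in I}\Phi[g(s,\tau^y,\alpha)].
\]
Conditionally on $s$, $\alpha$, $y_0$ and the other entries of $\tau$, the entry $\tau_s$ is uniform in $I$. Hence $\E\,\Phi[V(\alpha)]\le\E\,\Phi[g]$. The same bound holds for $V(\alpha')$, since $(s,\tau,\alpha')$ and $(s,\tau,\alpha)$ have the same distribution. By \eqref{E:Three} and convexity,
\[
\E\,\Phi[\Delta_i]\le\tfrac23\,\E\,\Phi[g]+\tfrac13\,\E\,\Phi[w].
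\]
It remains to apply Lemma~\ref{L:Phi}{\bf (iii)} to $w$, with a single interval.
\end{proof}

\subsection{Different generations use coordinates of different sizes}

\begin{lemma}\label{L:Level}
Let $i\in[t]$, and suppose that $0<a\le b$ satisfy \eqref{E:q}--\eqref{E:a} with $j=j_i$ and $q=q_i$. Then $\E\,\Phi_{a,b}[\Delta_i]\ge2^{-27}$.
\end{lemma}

\begin{proof}
Condition on the interval $B=B_i(s)$, on $\tau$, and on all entries of $\alpha$ other than $\beta=(\alpha_{u,i})_{u\in B}$. Then $s$ is uniform in $B$, the vector $\beta$ is uniform in $[q_i]^B$, and they are independent. By Lemma~\ref{L:Geom}{\bf (iv)}, the formula
\[
F(\beta)=\frac{f(x_{s,i}(\tau,\alpha))}{3r_i}
\]
defines a map $F:[q_i]^B\to\ell_p^m$ which does not depend on $s\in B$. Moreover, $\Delta_i=F(\beta)-F(\beta^s)$. Since $\varphi_i\le r_i/2$, Lemma~\ref{L:Geom}{\bf (v)} shows that $F$ satisfies {\bf (F1)}.

Call $u\in B$ {\it open} if $\varphi_i(\tau_u)\ge r_i/4$. Given $B$, these events are independent, and each has probability at least $\frac12$. So with probability at least $\frac12$, at least $j_i/2$ elements of $B$ are open. Suppose that this is the case. If two elements of $[q_i]^B$ differ in at least $3j_i/4$ places, then they differ in at least $j_i/4$ open places. By Lemma~\ref{L:Geom}{\bf (v)} and \eqref{E:f}, the distance between their images under $F$ is at least
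\[
\frac{\sqrt2}{12}\Big(\frac{j_i}4\Big)^{1/p}\ge\frac{j_i^{1/p}}{40}.
\]
Thus {\bf (F2)} holds as well, and by Proposition~\ref{P:Window} the conditional expectation of $\Phi_{a,b}[\Delta_i]$ is at least $2^{-26}$. Since $\Phi_{a,b}\ge0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Example}]
Choose $C_0=C_0(p)\ge3$ so large that $R\ge(2t)^{C_0}$ implies
\begin{align}
R^{1/4}&\ge32\,(400t^p)^{p'}(t+3)\log R,\label{E:R1}\\
R^{1/4}&\ge4\,(800t^{p/2})^{1/\kappa},\label{E:R2}\\
\frac{(2t/R)^p}{p(p-1)}&\le2^{-28}.\label{E:R3}
\end{align}
The bound on the cardinality follows from \eqref{E:R1} and Lemma~\ref{L:Size}.

Let $m\le R^{t+3/2}$, and let $f$ satisfy \eqref{E:f}. We may assume that $D\le t$, since otherwise there is nothing to prove. Define $b_1,\dots,b_{t+1}$ and $a_1,\dots,a_t$ by
\[
b_i^p=R^{\frac14-i},\qquad a_i=2b_{i+1}.
\]
Then $a_i\le b_i$, and the intervals $(a_i/2,b_i)=(b_{i+1},b_i)$ are pairwise disjoint.

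We check the hypotheses of Lemma~\ref{L:Level}. We have $\log(2m+1)\le(t+3)\log R$, $\log q_i\ge R$ and $b_i^p=R^{1/4}/\log q_i$. Hence \eqref{E:q} and \eqref{E:b} follow from \eqref{E:R1}. Next, $j_i/m\ge R^{-i-1/2}$, so that
\[
a_i^p=2^pR^{-i-\frac34}\le4R^{-1/4}\,\frac{j_i}m.
\]
Hence \eqref{E:a} follows from \eqref{E:R2}.

By Lemmas~\ref{L:Level} and~\ref{L:Inherit}, together with \eqref{E:R3} and $J\ge R$, we get
\[
\E\,\Phi_{a_i,b_i}[g]\ge2^{-27}-2^{-28}=2^{-28}\qquad(i\in[t]).
\]
We add these inequalities and use Lemma~\ref{L:Phi}{\bf (iii)} and \eqref{E:g}:
\[
2^{-28}\,t\le\frac{\E\|g\|_p^p}{p(p-1)}\le\frac{D^p(2t)^{p/2}}{p(p-1)}.
\]
Therefore $D\ge c_0t^\kappa$, where $c_0=2^{-1/2}\big(2^{-28}p(p-1)\big)^{1/p}$.
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Let $K=\max\{16C_0,80\}$ and $c=c_0/(2K)$. Put
\[
\lambda=\frac m{\log n},\qquad t=\left\lfloor\frac{\log\log n}{K\log\lambda}\right\rfloor.
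\]
Note that $\lambda\ge\log\log n\ge2$. If $t=0$, the asserted lower bound is less than $1$, and any $n$-point set will do. So let $t\ge1$. Then $t\le\lambda$ and $\lambda^{Kt}\le\log n$.

Let $R$ be the largest integer with $2tR^{t+1}\le\log n$. Since
\[
2t\,(\lambda^{K/4})^{t+1}\le\lambda^{2+Kt/2}\le\log n,
\]
we have
\[
R\ge\lfloor\lambda^{K/4}\rfloor\ge\lambda^{K/8}\ge(2t)^{K/16}\ge(2t)^{C_0}.
\]
In particular $R\ge t+1$ and $R^{1/2}\ge\lambda^5$. By the maximality of $R$,
\[
m=\lambda\log n<2t\lambda(R+1)^{t+1}\le6t\lambda R^{t+1}\le\lambda^5R^{t+1}\le R^{t+3/2}.
\]
By Theorem~\ref{T:Example}, the set $X_{t,R}$ has at most $n$ points, and every embedding of it into $\ell_p^m$ has distortion at least
\[
c_0t^\kappa\ge c_0\Big(\frac{\log\log n}{2K\log\lambda}\Big)^\kappa\ge c\Big(\frac{\log\log n}{\log\lambda}\Big)^\kappa.
\]
Finally, we add arbitrary points of $\ell_p$ to obtain exactly $n$ points.
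\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Dim}]
It suffices to consider $m=\lfloor(\log n)^{1+\varepsilon}\rfloor$. For large $n$ we have $m\ge\log n\cdot\log\log n$. Also $\log(m/\log n)\le\varepsilon\log\log n$. Since $1/\kappa=2p/(2-p)$, the distortion in Theorem~\ref{T:Main} is at least $c\varepsilon^{-\kappa}=2D$.
\end{proof}

\begin{remark}
Taking $m=\lceil\log n\cdot\log\log n\rceil$ in Theorem~\ref{T:Main}, we see that dimension $O(\log n)$ forces distortion of order at least $(\log\log n/\log\log\log n)^{1/p-1/2}$.
\end{remark}

\section{More general targets}\label{S:General}

In another common form of Problem~\ref{P:JL} (see \cite{Nao18}) the target may be any subspace of $\ell_p$ or $L_p$ of dimension $O(\log n)$, chosen to suit the given set. This freedom does not change the answer. We use the following result of Bourgain, Lindenstrauss and Milman; the logarithmic factor was later improved by Talagrand \cite{Tal95}.

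\begin{theorem}[\cite{BLM89}]\label{T:BLM}
For $1<p<2$ there is $C_p$ such that every subspace of $L_p$ of dimension $d\ge2$ admits a linear $2$-embedding into $\ell_p^m$ with $m\le C_p\,d(\log d)^3$.
\end{theorem}

\begin{corollary}
Let $1<p<2$, $D\ge1$ and $\eta=\frac12\varepsilon(p,2D)$. For all sufficiently large $n$ there is an $n$-point subset of $\ell_p$ which has no $D$-embedding into any subspace of $L_p$ of dimension at most $(\log n)^{1+\eta}$.
\end{corollary}

\begin{proof}
Take the set given by Corollary~\ref{C:Dim} for distortion $2D$. For large $n$, Theorem~\ref{T:BLM} gives a $2$-embedding of any such subspace into $\ell_p^m$ with $m\le(\log n)^{1+2\eta}$. A $D$-embedding of the set into the subspace would therefore contradict Corollary~\ref{C:Dim}.
\end{proof}

We do not determine the optimal dimension for $1<p<2$. It lies between our bound $(\log n)^{1+\varepsilon}$ and the bound $n^{o(1)}$ of \cite{OAI26}, and the sets $X_{t,R}$ cannot close this gap. Indeed, apply the Johnson--Lindenstrauss lemma in each of the $J\le\log n$ copies of $H$, and recall that $\ell_2^d$ admits a $2$-embedding into $\ell_p^{O(d)}$ \cite{FLM77}. This embeds $X_{t,R}$ with bounded distortion into $\ell_p^m$ with $m=O((\log n)^2)$. So the following question is left open.

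\begin{problem}
Let $1<p<2$. Are there constants $C$ and $D$ such that every $n$-point subset of $\ell_p$, $n\ge4$, admits a $D$-embedding into $\ell_p^m$ with $m\le(\log n)^C$?
\end{problem}

\end{document}
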